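\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{question*}{Question}

\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\cf{\operatorname{cf}}
\def\wH{\widetilde H}

\title[The Mittag-Leffler condition and the derived limit over $\omega_n$]{The Mittag-Leffler condition and the vanishing of the $n$-th derived limit over $\omega_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study ${\lim}^n$ of inverse systems indexed by $\omega_n$ that consist of abelian groups of cardinality less than $\aleph_n$. We prove in ZFC that ${\lim}^2_{\alpha<\omega_2}\bigoplus_\alpha A\neq 0$ for every abelian group $A\ne0$. For $n\geq 3$ we show that, consistently, ${\lim}^n$ vanishes on all such systems whose subsequences satisfy the transfinite Mittag-Leffler condition. This can be forced without collapsing cardinals if and only if $2^{\aleph_{n-2}}=\aleph_{n-1}$. It follows that the statement $\check H^n(\omega_n;\ZZ)\neq 0$ is a theorem of ZFC for $n\leq 2$ and is independent of ZFC for every $n\geq 3$. This answers a question of Bergfalk and Lambie-Hanson.
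\end{abstract}

\maketitle

\section*{Introduction}

For an inverse sequence of abelian groups the only higher derived limit that can be nonzero is ${\lim}^1$, and it vanishes under Grothendieck's Mittag-Leffler condition. Carelli and Ivanov \cite{CI} found a transfinite version of this condition which is both necessary and sufficient. Their work is confined to the index set $\omega$. In this paper we ask what conditions of this kind can say about the next index sets $\omega_1,\omega_2,\dots$

We call an inverse system $S$ indexed by an ordinal \emph{sequentially Mittag-Leffler} if each of its subsequences $S_{\alpha_0}\leftarrow S_{\alpha_1}\leftarrow\cdots$ has ${\lim}^1=0$. Equivalently, each subsequence satisfies the condition of \cite[Th.~3.1]{CI}. Epimorphic systems are examples. Goblot \cite{Go} proved that ${\lim}^kS=0$ for $k\geq n+2$ if $S$ is indexed by $\omega_n$, and the same argument gives ${\lim}^{n+1}S=0$ if $S$ is sequentially Mittag-Leffler. Mitchell \cite{Mi1,Mi2} showed that these bounds are sharp. His examples, however, consist of groups that are as large as the index set.

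The basic epimorphic system with smaller groups is
\[ D(A)_\alpha=\bigoplus_{\xi<\alpha}A, \]
where $A$ is an abelian group and the transition maps are the projections. For $n\geq1$ the group ${\lim}^n_{\alpha<\omega_n}D(A)_\alpha$ is the \v Cech cohomology group $\check H^n(\omega_n;A)$ of the ordinal $\omega_n$ with its order topology \cite{BL,Be1}. It is nonzero for $A=\bigoplus_{\omega_n}\ZZ$, which is a form of Mitchell's theorem \cite{Be1}. For $n=1$ it is also nonzero for $A=\ZZ$. This is the classical existence of nontrivial coherent sequences on $\omega_1$, which are produced, for example, by Todorcevic's walks \cite{To}. Bergfalk and Lambie-Hanson \cite{BL} proved that $\check H^n(\omega_n;\ZZ)\ne0$ for all $n$ if $V=L$, and asked whether this holds in ZFC. The question is one of the main motivations for the theory of higher walks \cite{Be1,Be2}. Nonvanishing theorems for related systems have been obtained from guessing principles or with large coefficient groups \cite{VV,CL,Ca}. To our knowledge, the question has not been settled for any $n\geq2$.

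We settle it for all $n$. Our first main result is the following theorem of ZFC (Th.~\ref{th:two}).

\begin{theorem*}
For every nonzero abelian group $A$ we have
\[ \underset{\alpha<\omega_2}{{\lim}^2}\ \bigoplus_{\xi<\alpha}A\neq0 .\]
In particular, $\check H^2(\omega_2;\ZZ)\ne0$.
\end{theorem*}

This pattern stops at $\omega_3$. Our second main result is the following theorem (Cor.~\ref{cor:main}).

\begin{theorem*}
For $n\geq3$ the following statements are equivalent:
\begin{enumerate}
\item $2^{\aleph_{n-2}}=\aleph_{n-1}$;
\item in some cardinal-preserving forcing extension ${\lim}^n_{\alpha<\omega_n}D(\ZZ)_\alpha=0$;
\item in some cardinal-preserving forcing extension ${\lim}^nS=0$ for every sequentially Mittag-Leffler system $S$ indexed by $\omega_n$ with $|S_\alpha|<\aleph_n$ for all $\alpha$.
\end{enumerate}
\end{theorem*}

So for every $n\geq3$ the statement $\check H^n(\omega_n;\ZZ)\ne0$ is independent of ZFC. No large cardinals are needed. In the same extension ${\lim}^{n+1}$ vanishes on \emph{all} systems of groups of cardinality less than $\aleph_n$ indexed by $\omega_n$ (Th.~\ref{th:forcing}). Thus the size of the groups in Mitchell's examples cannot be reduced in ZFC when $n\geq 3$.

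The threshold between $2$ and $3$ comes from inverse sequences. Suppose that an $n$-cocycle is trivialized on two sets of ordinals, and that the trivializations agree on the intersection $r$. The obstruction to gluing them lies in ${\lim}^{n-2}$ of the system restricted to $r$. If $r$ has countable cofinality, this is a derived limit of a sequence. It is zero for $n\geq4$, and for $n=3$ it is killed by the Mittag-Leffler condition. This allows us to trivialize all cocycles by an iterated forcing. For $n=2$ the obstruction lies in a quotient of ${\lim}^0$ with at least $2^{\aleph_0}$ elements, which is enough to encode any countable structure. We use this to show that the vanishing of ${\lim}^2$ implies a uniformization property of $\omega_2$, and that this property is false.

Several ideas are borrowed. The construction in \S\ref{ss:slices} is a variant of the inductive proofs of Mitchell's theorem, see \cite{Be1,CL}. The refutation of uniformization is modelled on Shelah's theorem that, under the continuum hypothesis, colourings of club ladder systems on $\omega_2$ cannot always be uniformized \cite[Appendix, \S3]{Sh2}. Its method, in which each colouring in an infinite sequence encodes the uniformization of the previous one, goes back to Devlin and Shelah \cite{DS}. Our iteration is of the kind used for generalizations of Martin's axiom \cite{Sh1,Ba}. The iteration theorems of these papers require compatible conditions to have a greatest lower bound, so we prove the chain condition directly.

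We treat each $n\geq3$ separately. By Theorem~\ref{th:arith}, vanishing for all $n\geq3$ at once would imply $2^{\aleph_j}=\aleph_{j+1}$ for $1\leq j<\omega$. This leads to a question that we leave open.

\begin{question*}
Let $n\geq3$. Is $\check H^n(\omega_n;\ZZ)=0$ consistent with the generalized continuum hypothesis?
\end{question*}

\section{Derived limits of systems indexed by ordinals}

\subsection{Cochains and slices}

Let $S$ be an inverse system of abelian groups indexed by an ordinal. For $\alpha\leq\beta$ we denote the map $S_\beta\to S_\alpha$ by $x\mapsto x|\alpha$. For a set of indices $u$ and $k\geq0$ we set
\[ C^k(u,S)=\prod_{\alpha_0<\dots<\alpha_k\text{ in }u}S_{\alpha_0}, \]
\[ (\partial x)(\alpha_0,\dots,\alpha_{k+1})=x(\alpha_1,\dots,\alpha_{k+1})|\alpha_0+\sum_{i=1}^{k+1}(-1)^ix(\alpha_0,\dots,\widehat{\alpha_i},\dots,\alpha_{k+1}). \]
The cohomology group $H^k(u,S)$ of this complex is ${\lim}^k$ of the restriction of $S$ to $u$. If $u'$ is a cofinal subset of $u$, then restriction of cochains induces an isomorphism
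\begin{equation}\label{eq:cofinal}
H^k(u,S)\cong H^k(u',S).
\end{equation}
For these facts see \cite{Je,Mi2}. In particular, $H^k(u,S)=0$ for $k\geq1$ if $u$ is empty or has a largest element. Any cochain on a subset of $u$ can be extended to $u$ by zero. Together with \eqref{eq:cofinal} this shows that any cocycle on a cofinal subset of $u$ extends to a cocycle on $u$.

If $u$ is a cofinal subset of a limit ordinal $\delta$, and $\delta$ is an index of $S$, we augment the complex by $C^{-1}(u,S)=S_\delta$, where $(\partial x)(\alpha)=x|\alpha$. The cohomology of the augmented complex in degrees $k\geq0$ does not depend on $u$, and we denote it by $\wH^k(\delta,S)$. So
\[ \wH^0(\delta,S)=\operatorname{Coker}\big(S_\delta\to \lim_{\alpha<\delta}S_\alpha\big),\qquad \wH^k(\delta,S)=H^k(\delta,S)\quad\text{for }k\geq1. \]

Let $x\in C^k(v,S)$, let $u\subseteq v$, and let $\beta\in v$ be greater than all elements of $u$. The \emph{slice} of $x$ at $\beta$ is the cochain $x_\beta\in C^{k-1}(u,S)$ given by
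\[ x_\beta(\alpha_0,\dots,\alpha_{k-1})=x(\alpha_0,\dots,\alpha_{k-1},\beta). \]
For $k=0$ we use slices only when $u$ is cofinal in a limit ordinal $\delta$, and then $x_\beta=x(\beta)|\delta$. In all cases
\begin{equation}\label{eq:slice}
(\partial x)_\beta=\partial(x_\beta)+(-1)^{k+1}x\qquad\text{on }u.
\end{equation}
For $\beta<\beta'$ we write $x_{\beta,\beta'}=(x_{\beta'})_\beta$. If $k\geq1$, then to give a $k$-cochain $x$ on $v$ is the same as to give its slices $x_\beta\in C^{k-1}(v\cap\beta,S)$ for $\beta\in v$. By \eqref{eq:slice}, $x$ is a cocycle if and only if
\begin{equation}\label{eq:cocycle}
\partial(x_\beta)=(-1)^kx\qquad\text{on }v\cap\beta\quad\text{for all }\beta\in v.
\end{equation}

The next lemma is due to Goblot \cite{Go}. We include the proof because our hypothesis is weaker than the usual one.

\begin{lemma}\label{lemma:goblot}
Let $u$ have cofinality at most $\omega_j$. Then $H^k(u,S)=0$ for $k\geq j+2$. If $S$ is sequentially Mittag-Leffler, then also $H^{j+1}(u,S)=0$.
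\end{lemma}
\begin{proof}
We use induction on $j$. For $j=0$ the assertion follows from \eqref{eq:cofinal}, because ${\lim}^k$ of a sequence is zero for $k\geq2$. For $j>0$ we may assume that $u$ has order type $\omega_j$. Given a $k$-cocycle $c$ with $k$ in the stated range, we construct the slices of a cochain $b$ with $\partial b=c$ by recursion. Assume that $b$ is defined on $u\cap\beta$ and $\partial b=c$ there. By \eqref{eq:cocycle}, $c_\beta-(-1)^kb$ is a $(k-1)$-cocycle on $u\cap\beta$. This set has cofinality at most $\omega_{j-1}$, so there is $b_\beta$ with $\partial(b_\beta)=c_\beta-(-1)^kb$. By \eqref{eq:slice} we get $(\partial b)_\beta=c_\beta$.
\end{proof}

\subsection{The systems $D(A)$}

We regard $D(A)$ as a system indexed by a sufficiently large ordinal, and we write $A^{(X)}=\bigoplus_XA$.

\begin{lemma}\label{lemma:coeff}
If $n\geq1$ and $\lambda=\omega_{n-1}$, then $H^k(\omega_n,D(A))\cong H^k(\omega_n,D(A^{(\lambda)}))$.
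\end{lemma}
\begin{proof}
The map $(\xi,\eta)\mapsto\lambda\cdot\xi+\eta$ gives isomorphisms $D(A^{(\lambda)})_\alpha\cong D(A)_{\lambda\cdot\alpha}$ compatible with the projections. The ordinals $\lambda\cdot\alpha$ with $\alpha<\omega_n$ form a cofinal subset of $\omega_n$.
\end{proof}

Let $W$ be an abelian group. A cochain $x$ with coefficients in $D(W^{(\lambda)})$ has \emph{components} $x^\nu$, $\nu<\lambda$, with coefficients in $D(W)$. Taking a component commutes with $\partial$, with restriction and with slices. Each value of $x$ has only finitely many nonzero components.

Let $\lambda$ be a regular uncountable cardinal. A \emph{$\lambda$-filtration} of a set $u$ is an increasing continuous sequence $(a_\nu)_{\nu<\lambda}$ of subsets of cardinality less than $\lambda$ with union $u$. Any two $\lambda$-filtrations of $u$ agree on a club (closed unbounded subset) of $\lambda$.

\begin{lemma}\label{lemma:closure}
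Let $(a_\nu)$ be a $\lambda$-filtration of $u$, and let $x\in C^k(u,D(W^{(\lambda)}))$, $k\geq0$. Then $x^\nu$ vanishes on $a_\nu$ for all $\nu$ in a club of $\lambda$.
\end{lemma}
\begin{proof}
For each $\eta<\lambda$ there is $f(\eta)<\lambda$ such that $x^\nu$ vanishes on $a_\eta$ for all $\nu\geq f(\eta)$. Any limit ordinal $\nu$ closed under $f$ has the required property.
\end{proof}

\section{Vanishing of the derived limit implies uniformization}

\subsection{Cocycles with prescribed slices}\label{ss:slices}

In this subsection $m\geq0$ and $\lambda=\omega_{m+1}$.

\begin{lemma}\label{lemma:prescribed}
Let $\beta$ be an ordinal of cofinality $\lambda$, and let $(\delta_\nu)_{\nu<\lambda}$ be the increasing enumeration of a club $C\subseteq\beta$. Assume that a class $g_\nu\in\wH^m(\delta_\nu,D(W))$ is given for every limit ordinal $\nu<\lambda$. Then there is a cocycle $z\in C^{m+1}(C,D(W^{(\lambda)}))$ such that, for every limit ordinal $\nu<\lambda$, the component $z^\nu$ vanishes on $C\cap\delta_\nu$, and its slice $z^\nu_{\delta_\nu}$ is a cocycle on $C\cap\delta_\nu$ representing $g_\nu$.
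\end{lemma}
\begin{proof}
We define the slices $z_{\delta_\nu}$ by recursion so that \eqref{eq:cocycle} holds and all components of $z_{\delta_\nu}$ with index greater than $\nu$ are zero. At step $\nu$ the previous slices form a cocycle $z$ on $C\cap\delta_\nu$ with coefficients in $D(W^{(\nu)})$. This system is epimorphic and $|C\cap\delta_\nu|\leq\aleph_m$. By Lemma~\ref{lemma:goblot} there is $y\in C^m(C\cap\delta_\nu,D(W^{(\nu)}))$ with $\partial y=(-1)^{m+1}z$. If $\nu$ is not a limit ordinal, we set $z_{\delta_\nu}=y$. Otherwise we obtain $z_{\delta_\nu}$ from $y$ by placing a cocycle representing $g_\nu$ in the component $\nu$.
\end{proof}

The next proposition is a quantitative form of Mitchell's theorem.

\begin{proposition}\label{prop:many}
If $A\neq0$ and $\cf\delta=\omega_m$, then $\wH^m(\delta,D(A^{(\omega_m)}))$ has at least $2^{\aleph_m}$ elements.
\end{proposition}
\begin{proof}
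The proof is by induction on $m$. Let $m=0$, fix a nonzero $w\in A^{(\omega)}$ and a cofinal subset of $\delta$ of order type $\omega$. Every function $\delta\to\{0,w\}$ supported on this subset defines an element of $\lim_{\alpha<\delta}D(A^{(\omega)})_\alpha$. Two such functions have the same class in $\wH^0$ only if they differ at finitely many points. This gives $2^{\aleph_0}$ classes.

Assume the assertion for $m$, and let $\cf\beta=\lambda$. Set $W=A^{(\omega_m)}$, so that $W^{(\lambda)}\cong A^{(\lambda)}$. Let $z$ and $z'$ be the cocycles given by Lemma~\ref{lemma:prescribed} for two families $(g_\nu)$ and $(g'_\nu)$ and the same club $C$. Suppose that $z-z'=\partial y$. By Lemma~\ref{lemma:closure}, $y^\nu$ vanishes on $C\cap\delta_\nu$ for club many limit ordinals $\nu$. For such $\nu$, formula \eqref{eq:slice} gives $(z-z')^\nu_{\delta_\nu}=\partial(y^\nu_{\delta_\nu})$, and hence $g_\nu=g'_\nu$. So families that differ on a stationary set give different classes in $H^{m+1}(C,D(W^{(\lambda)}))$.

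By induction there is a nonzero choice of $g_\nu$ whenever $\cf\nu=\omega_m$. The set of such $\nu$ is stationary, so it can be split into $\lambda$ disjoint stationary sets. Choosing $g_\nu$ nonzero exactly on a union of some of these sets, we obtain $2^\lambda$ classes.
\end{proof}

\subsection{Twins and colourings}\label{ss:twins}

From here to the end of Section~\ref{s:nonvanishing} we use the notation
\[ m\geq0,\qquad n=m+2,\qquad \lambda=\omega_{m+1},\qquad \kappa=\omega_n. \]
For each $\beta$ with $\lambda\leq\beta<\kappa$ we fix a bijection $e_\beta:\lambda\to\beta$ and set
\[ N_\beta(\nu)=\{e_\beta(\eta)\mid\eta<\nu\}. \]
This is a $\lambda$-filtration of $\beta$. A \emph{club system} is a family $E=(E_\beta)_{\lambda\leq\beta<\kappa}$ of clubs of $\lambda$. Two distinct ordinals $\beta,\beta'$ are called \emph{$E$-twins at level $\nu$} if
\[ \nu\in E_\beta\cap E_{\beta'}\qquad\text{and}\qquad N_\beta(\nu)=N_{\beta'}(\nu). \]
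A \emph{colouring} is a function $\gamma(\beta,\nu)$, defined for $\lambda\leq\beta<\kappa$ and $\nu<\lambda$, that takes at most $2^{\aleph_m}$ values. We say that $E$ \emph{uniformizes} $\gamma$ if $\gamma(\beta,\nu)=\gamma(\beta',\nu)$ whenever $\beta,\beta'$ are $E$-twins at a level $\nu$ of cofinality $\omega_m$. This property is preserved when the clubs $E_\beta$ are replaced by smaller clubs.

\begin{proposition}\label{prop:uniform}
Assume that $H^n(\kappa,D(A))=0$ for some $A\neq0$. Then every colouring is uniformized by some club system.
\end{proposition}
\begin{proof}
Set $W=A^{(\omega_m)}$. By Lemma~\ref{lemma:coeff} we have $H^n(\kappa,D(W^{(\lambda)}))=0$. Let $\gamma$ be a colouring. Using Proposition~\ref{prop:many}, for each $\delta<\kappa$ of cofinality $\omega_m$ we fix an injective map $G_\delta$ from the set of values of $\gamma$ to $\wH^m(\delta,D(W))$. We will encode $\gamma$ in a cocycle $c\in C^n(\kappa,D(W^{(\lambda)}))$.

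\emph{Step 1. Difference classes.} Let $c$ be any such cocycle. Let $\nu<\lambda$, and let $a$ be a cofinal subset of an ordinal $\delta$ of cofinality $\omega_m$. We set
\[ X(a,\nu)=\{\beta\mid \lambda\leq\beta<\kappa,\ \ N_\beta(\nu)=a,\ \ c^\nu_\beta\text{ vanishes on }a\}. \]
All elements of this set are at least $\delta$. Let $\beta<\beta'$. Taking the slice at $\beta$ of the equation $\partial(c_{\beta'})=(-1)^nc$, we obtain
\begin{equation}\label{eq:two}
\partial(c_{\beta,\beta'})=(-1)^m(c_\beta-c_{\beta'})\qquad\text{on }\beta.
\end{equation}
So if $\beta,\beta'\in X(a,\nu)$, then $c^\nu_{\beta,\beta'}$ is an $m$-cocycle on $a$. We denote its class by $h(\beta,\beta')\in\wH^m(\delta,D(W))$, omitting $a$ and $\nu$ from the notation. If $\beta_0<\beta$ also lies in $X(a,\nu)$, then the slice of \eqref{eq:two} at $\beta_0$ shows that $c_{\beta,\beta'}$ and $c_{\beta_0,\beta'}-c_{\beta_0,\beta}$ differ on $a$ by a coboundary. Therefore
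\begin{equation}\label{eq:additive}
h(\beta,\beta')=h(\beta_0,\beta')-h(\beta_0,\beta).
\end{equation}

\emph{Step 2. Construction of $c$.} We construct a cocycle $c$, and a club $F_\beta\subseteq\lambda$ for each $\beta<\kappa$ of cofinality $\lambda$, with the following property.
\begin{itemize}
\item[$(*)$] If $\nu\in F_\beta$ has cofinality $\omega_m$, then $a=N_\beta(\nu)$ is a cofinal subset of an ordinal $\delta$ of cofinality $\omega_m$, and $\beta\in X(a,\nu)$. Moreover, if $\beta_0=\min X(a,\nu)$ is less than $\beta$, then
\[ h(\beta_0,\beta)=G_\delta(\gamma(\beta,\nu))-G_\delta(\gamma(\beta_0,\nu)). \]
\end{itemize}
We define the slices $c_\beta$ by recursion on $\beta<\kappa$ so that \eqref{eq:cocycle} holds. At step $\beta$ the cocycle $c$ is already defined on $\beta$, and hence so are the sets $X(a,\nu)\cap\beta$. Since $\cf\beta\leq\omega_{n-1}$, Lemma~\ref{lemma:goblot} gives an $(m+1)$-cochain $t$ on $\beta$ with $\partial t=(-1)^nc$. If $\cf\beta\ne\lambda$, we set $c_\beta=t$.

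Assume that $\cf\beta=\lambda$. Choose a club $C\subseteq\beta$ with increasing enumeration $(\delta_\nu)_{\nu<\lambda}$, and write $a_\nu=N_\beta(\nu)$. By Lemma~\ref{lemma:closure} there is a club $F\subseteq\lambda$ of limit ordinals such that for $\nu\in F$
\[ C\cap\delta_\nu\subseteq a_\nu\subseteq\delta_\nu\qquad\text{and}\qquad t^\nu\text{ vanishes on }a_\nu. \]
Suppose that $\nu\in F$ has cofinality $\omega_m$ and that $X(a_\nu,\nu)\cap\beta$ is nonempty, with least element $\beta_0$. The slice at $\beta_0$ of the equation for $t$ reads $\partial(t_{\beta_0})=(-1)^m(c_{\beta_0}-t)$. Hence $t^\nu_{\beta_0}$ is a cocycle on $a_\nu$, and we set
\[ g_\nu=G_{\delta_\nu}(\gamma(\beta,\nu))-G_{\delta_\nu}(\gamma(\beta_0,\nu))-[t^\nu_{\beta_0}]\ \in\ \wH^m(\delta_\nu,D(W)). \]
For all other limit ordinals $\nu$ we set $g_\nu=0$. Take the cocycle $z$ on $C$ given by Lemma~\ref{lemma:prescribed}, extend it to a cocycle on $\beta$, and set
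\[ c_\beta=t+z. \]
Let $F_\beta\subseteq F$ be a club such that $z^\nu$ vanishes on $a_\nu$ for all $\nu\in F_\beta$.

Let us check $(*)$. Take $\nu\in F_\beta$ of cofinality $\omega_m$. Then $c^\nu_\beta$ vanishes on $a_\nu$, so $\beta\in X(a_\nu,\nu)$. Suppose that $\beta_0=\min X(a_\nu,\nu)<\beta$. By \eqref{eq:cocycle}, the slices $z^\nu_{\delta_\nu}$ and $z^\nu_{\beta_0}$ are cocycles on $a_\nu$. The first one represents $g_\nu$, because it does so on the cofinal subset $C\cap\delta_\nu$. The second one has the same class: either $\beta_0=\delta_\nu$, or $\beta_0>\delta_\nu$ and
\[ \partial(z_{\delta_\nu,\beta_0})=(-1)^{m+1}(z_{\delta_\nu}-z_{\beta_0}). \]
Thus $h(\beta_0,\beta)=[t^\nu_{\beta_0}]+g_\nu$, as required.

\emph{Step 3. The club system.} By assumption $c=\partial b$ for some $(m+1)$-cochain $b$ on $\kappa$. Using Lemma~\ref{lemma:closure}, we choose a club system $E$ such that for all $\beta$ and all $\nu\in E_\beta$:
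\begin{itemize}
\item $c^\nu_\beta$ and $b^\nu_\beta$ vanish on $N_\beta(\nu)$;
\item if $\cf\beta=\lambda$, then $\nu\in F_\beta$;
\item if $\cf\beta<\lambda$, then $N_\beta(\nu)$ is cofinal in $\beta$.
\end{itemize}
Let $\beta<\beta'$ be $E$-twins at a level $\nu$ of cofinality $\omega_m$, and set $a=N_\beta(\nu)$. Since $a\subseteq\beta$, it is not cofinal in $\beta'$. So $\cf\beta'=\lambda$, and $(*)$ applies to $\beta'$. Let $\delta=\sup a$. Both $\beta$ and $\beta'$ lie in $X(a,\nu)$. Let $\beta_0$ be the least element of this set. If $\beta_0<\beta$, then $a$ is not cofinal in $\beta$ either, and $(*)$ also applies to $\beta$. Using \eqref{eq:additive} in this case, and $(*)$ alone if $\beta_0=\beta$, we get
\[ h(\beta,\beta')=G_\delta(\gamma(\beta',\nu))-G_\delta(\gamma(\beta,\nu)). \]
On the other hand, applying \eqref{eq:slice} twice to $c=\partial b$, we obtain
\[ c_{\beta,\beta'}=\partial(b_{\beta,\beta'})+(-1)^m(b_\beta-b_{\beta'})\qquad\text{on }a. \]
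The $\nu$-th components of $b_\beta$ and $b_{\beta'}$ vanish on $a$, so $h(\beta,\beta')=0$. Since $G_\delta$ is injective, $\gamma(\beta,\nu)=\gamma(\beta',\nu)$.
\end{proof}

\section{Nonvanishing theorems}\label{s:nonvanishing}

\subsection{Coherent club systems}

We call a club system $E$ \emph{coherent} if for all $\beta$ and all $\nu\in E_\beta$ the following holds:
\begin{itemize}
\item $\nu$ is a limit ordinal and $N_\beta(\nu)\cap\lambda=\nu$;
\item if $\alpha\in N_\beta(\nu)$ and $\alpha\geq\lambda$, then $\nu\in E_\alpha$ and $N_\alpha(\nu)=N_\beta(\nu)\cap\alpha$.
\end{itemize}
A countable intersection of coherent club systems is a coherent club system.

\begin{lemma}\label{lemma:coherent}
For every club system $E$ there is a coherent club system $E'$ with $E'_\beta\subseteq E_\beta$ for all $\beta$.
\end{lemma}
\begin{proof}
We define $E'_\beta$ by recursion on $\beta$. For $\lambda\leq\alpha<\beta$ choose a club $K_\alpha\subseteq E'_\alpha$ on which the filtrations $N_\alpha(\nu)$ and $N_\beta(\nu)\cap\alpha$ of $\alpha$ agree. The set of $\nu$ that lie in $K_\alpha$ for all $\alpha\in N_\beta(\nu)\setminus\lambda$ is a diagonal intersection of clubs. We intersect it with $E_\beta$ and with a club of limit ordinals $\nu$ satisfying $N_\beta(\nu)\cap\lambda=\nu$.
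\end{proof}

\begin{lemma}\label{lemma:split}
Let $E$ be coherent, $\beta\neq\beta'$ and $\nu\in E_\beta\cap E_{\beta'}$. Assume that $N_\beta(\nu)$ and $N_{\beta'}(\nu)$ have the same order type. Then either $\beta,\beta'$ are $E$-twins at level $\nu$, or there are $E$-twins $\alpha,\alpha'$ at level $\nu$ with $\alpha<\beta$ and $\alpha'<\beta'$.
\end{lemma}
\begin{proof}
Set $a=N_\beta(\nu)$ and $a'=N_{\beta'}(\nu)$. Then $a\cap\lambda=a'\cap\lambda=\nu$, and for $\xi\in a\cap a'$ with $\xi\geq\lambda$ we have $a\cap\xi=N_\xi(\nu)=a'\cap\xi$. So $a\cap a'$ is an initial segment of both $a$ and $a'$. Assume that $a\neq a'$. Since the order types are equal, this initial segment is proper in both sets. The ordinals $\alpha=\min(a\setminus a')$ and $\alpha'=\min(a'\setminus a)$ are distinct and at least $\lambda$. By coherence $\nu\in E_\alpha\cap E_{\alpha'}$ and $N_\alpha(\nu)=a\cap a'=N_{\alpha'}(\nu)$.
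\end{proof}

\begin{corollary}\label{cor:twins}
Every club system $E$ has twins at some level of cofinality $\omega_m$.
\end{corollary}
\begin{proof}
We may assume that $E$ is coherent. For each $\beta$ choose $\nu_\beta\in E_\beta$ of cofinality $\omega_m$. Both $\nu_\beta$ and the order type of $N_\beta(\nu_\beta)$ are less than $\lambda$. Since $\kappa>\lambda$, there are two different $\beta$ for which both of these ordinals coincide. Now apply Lemma~\ref{lemma:split}.
\end{proof}

\subsection{Colourings that cannot be uniformized}

\begin{theorem}\label{th:arith}
Let $n\geq2$ and assume that $2^{\aleph_{n-2}}\geq\aleph_n$. Then $H^n(\omega_n,D(A))\neq0$ for every $A\neq0$.
\end{theorem}
\begin{proof}
Under this assumption $\gamma(\beta,\nu)=\beta$ is a colouring. By Corollary~\ref{cor:twins} no club system uniformizes it. The assertion follows from Proposition~\ref{prop:uniform}.
\end{proof}

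For $n=2$ no assumption is needed. The reason is that every limit ordinal below $\omega_1$ has cofinality $\omega$, so that uniformization applies at all levels.

\begin{theorem}\label{th:two}
For every $A\neq0$ we have $H^2(\omega_2,D(A))\neq0$.
\end{theorem}
\begin{proof}
Here $m=0$ and $\lambda=\omega_1$. Assume the contrary. By Proposition~\ref{prop:uniform} and Lemma~\ref{lemma:coherent}, every colouring is uniformized by a coherent club system, which can be chosen inside any given club system.

Let $\prec_\beta$ be the well-order on $\omega_1$ such that $\eta\prec_\beta\eta'$ if and only if $e_\beta(\eta)<e_\beta(\eta')$. We construct a decreasing sequence of coherent club systems $E^0\supseteq E^1\supseteq\cdots$, where $E^0$ is arbitrary. Given $E^j$, we set
\[ s_j(\beta,\nu)=\min\{\eta\in E^j_\beta\mid\eta>\nu\}, \]
and we let $\gamma_j(\beta,\nu)$ be the pair consisting of the ordinal $s_j(\beta,\nu)$ and the restriction of $\prec_\beta$ to this ordinal. There are only $2^{\aleph_0}$ pairs consisting of a countable ordinal and a relation on it, so $\gamma_j$ is a colouring. We choose $E^{j+1}$ so that it uniformizes $\gamma_j$.

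The club system $E_\beta=\bigcap_jE^j_\beta$ is coherent and uniformizes all the $\gamma_j$. By Corollary~\ref{cor:twins} there are ordinals $\beta,\beta'$ that are $E$-twins at some level. Choose them so that $\max(\beta,\beta')$ is as small as possible. Let $T$ be the set of all levels at which they are $E$-twins. It is nonempty, and it is closed in $\omega_1$ because the filtrations are continuous.

We claim that $T$ has no largest element. Let $\nu\in T$. Then $\nu$ has cofinality $\omega$, so $\gamma_j(\beta,\nu)=\gamma_j(\beta',\nu)$ for all $j$. In particular, the ordinals $s_j=s_j(\beta,\nu)=s_j(\beta',\nu)$ form a nondecreasing sequence. Let $s=\sup_js_j$. Then $\nu<s<\omega_1$. For $i\geq j$ we have $s_i\in E^j_\beta\cap E^j_{\beta'}$, and so $s\in E_\beta\cap E_{\beta'}$. The orders $\prec_\beta$ and $\prec_{\beta'}$ agree on each $s_j$, and hence on $s$. It follows that $N_\beta(s)$ and $N_{\beta'}(s)$ have the same order type. The second alternative of Lemma~\ref{lemma:split} contradicts the choice of $\beta,\beta'$. Therefore $s\in T$, which proves the claim.

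So $T$ is unbounded in $\omega_1$, and
\[ \beta=\bigcup_{\nu\in T}N_\beta(\nu)=\bigcup_{\nu\in T}N_{\beta'}(\nu)=\beta'. \]
This is a contradiction.
\end{proof}

\section{A model in which the derived limit vanishes}

In this section
\[ n\geq3,\qquad\mu=\omega_{n-2},\qquad\lambda=\omega_{n-1},\qquad\kappa=\omega_n. \]
We use standard facts about iterated forcing, for which see \cite{Ba,Ku}. A poset is called \emph{$\lambda$-closed} if every decreasing sequence of length less than $\lambda$ has a lower bound.

\subsection{Partial trivializations}

Let $S$ be a system indexed by $\kappa$ such that the underlying set of each $S_\alpha$ is a subset of $\lambda$. Every system of groups of cardinality less than $\aleph_n$ is isomorphic to such a system. Let $c\in C^k(\kappa,S)$ be a cocycle. We call the triple $(S,k,c)$ \emph{admissible} if either $k=n+1$, or $k=n$ and $S$ is sequentially Mittag-Leffler. In both cases Lemma~\ref{lemma:goblot} gives
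\begin{equation}\label{eq:admissible}
H^{k-1}(u,S)=0\ \text{ if }|u|\leq\mu,\qquad H^{k-2}(r,S)=0\ \text{ if }r\text{ has cofinality }\omega.
\end{equation}
The second equation is where we need $n\geq3$.

For an admissible triple we denote by $\QQ(S,c)$ the set of pairs $(u,b)$ such that
\[ u\subseteq\kappa,\qquad|u|\leq\mu,\qquad b\in C^{k-1}(u,S),\qquad\partial b=c\ \text{ on }u. \]
We call $u$ the \emph{domain} of the condition $(u,b)$. A condition is stronger than $(u,b)$ if its domain contains $u$ and its cochain extends $b$. The union of a decreasing sequence of length less than $\lambda$ is a condition, so $\QQ(S,c)$ is $\lambda$-closed.

\begin{lemma}\label{lemma:glue}
Let $(S,k,c)$ be admissible, and let $(u,b)$ and $(u',b')$ be conditions in $\QQ(S,c)$.
\begin{enumerate}
\item If $u\subseteq v\subseteq\kappa$ and $|v|\leq\mu$, then $(u,b)$ has an extension with domain $v$.
\item If $r=u\cap u'$ has cofinality $\omega$, and $b=b'$ on $r$, then the two conditions are compatible.
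\end{enumerate}
\end{lemma}
\begin{proof}
(1). The set $v$ is contained in a subset of $\kappa$ with a largest element. So there is a cochain $y$ on $v$ with $\partial y=c$. Then $b-y$ is a cocycle on $u$, and by \eqref{eq:admissible} it equals $\partial x$ for some $x\in C^{k-2}(u,S)$. Extend $x$ to $v$ by zero. Then $(v,y+\partial x)$ extends $(u,b)$.

(2). Set $v=u\cup u'$ and choose $y$ as above. We have $b-y=\partial x$ on $u$ and $b'-y=\partial x'$ on $u'$ for some $(k-2)$-cochains $x$ and $x'$. Their difference $x-x'$ is a cocycle on $r$. By \eqref{eq:admissible} it equals $\partial w$ for some $w\in C^{k-3}(r,S)$. Extend $w$ to $u'$ by zero and replace $x'$ by $x'+\partial w$. Now $x$ and $x'$ agree on $r$, so they have a common extension $\tilde x\in C^{k-2}(v,S)$. The condition $(v,y+\partial\tilde x)$ extends both conditions.
\end{proof}

By (1), the union of a generic filter on $\QQ(S,c)$ is a cochain $b$ on $\kappa$ with $\partial b=c$.

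\subsection{The iteration}

From now on we assume that $2^\mu=\lambda$. Then $\lambda^\mu=\lambda$ and $\kappa^\mu=\kappa$. We consider iterations $(\PP_\zeta,\dot\QQ_\zeta)$ with supports of cardinality at most $\mu$, in which each $\dot\QQ_\zeta$ is forced to be $\QQ(S,c)$ for some admissible triple. We show that they preserve all cardinals. The proof is by induction on the length, so we may assume that $\mu,\lambda,\kappa$ keep their meaning at all earlier stages.

Each $\PP_\zeta$ is $\lambda$-closed, being an iteration of $\lambda$-closed posets with supports of cardinality less than $\lambda$. So it adds no new $\mu$-sequences of ordinals, and an intersection of $\mu$ dense open subsets of $\PP_\zeta$ is dense. In particular, every element of $\dot\QQ_\zeta$ is forced to belong to the ground model.

We call $q\in\PP_\zeta$ \emph{flat with domain $u$} if for every $\xi$ in its support $q(\xi)$ is the canonical name of a pair $(u,b_\xi)$ from the ground model. The set $u$ is required to be the same for all $\xi$.

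\begin{lemma}\label{lemma:flat}
Let $i<\kappa$ have cofinality $\lambda$. Then every $p\in\PP_\zeta$ has a flat extension with a domain $u$ such that $u\cap i$ has cofinality $\omega$.
\end{lemma}
\begin{proof}
We construct conditions $p=q_0\geq q_1\geq\cdots$ and sets $\varnothing=v_0\subseteq v_1\subseteq\cdots$ of cardinality at most $\mu$. Suppose that $q_j$ and $v_j$ are given, and let $Z_j$ be the support of $q_j$. Intersecting at most $\mu$ dense open sets, we find $q'\leq q_j$ such that, for each $\xi\in Z_j$, the restriction of $q'$ to $\xi$ decides the value of $q_j(\xi)$. Denote this value by $(u_{j,\xi},b_{j,\xi})$. Let $v_{j+1}\subseteq\kappa$ be a set of cardinality at most $\mu$ that contains $v_j$, all the sets $u_{j,\xi}$, and an element of $i$ greater than all elements of $v_j\cap i$. Such an element exists because $\cf i>\mu$. By Lemma~\ref{lemma:glue}(1) there is $q_{j+1}\leq q'$ such that, for each $\xi\in Z_j$, its restriction to $\xi$ forces that the domain of $q_{j+1}(\xi)$ contains $v_{j+1}$.

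Set $u=\bigcup_jv_j$. By construction $u\cap i$ has cofinality $\omega$. For $\xi\in Z_j$ we have $u_{j,\xi}\subseteq v_{j+1}\subseteq u_{j+1,\xi}$, and $b_{j+1,\xi}$ extends $b_{j,\xi}$. So for $\xi\in\bigcup_jZ_j$ the union of the pairs $(u_{j,\xi},b_{j,\xi})$ has the form $(u,b_\xi)$.Let $q$ have support $\bigcup_jZ_j$, and let $q(\xi)$ be the canonical name of $(u,b_\xi)$. By induction on $\xi$, the restriction of $q$ to $\xi$ is a condition extending the restrictions of all the $q_j$. Indeed, if this holds for some $\xi$ in the support, then this restriction forces that $q(\xi)$ is the union of the decreasing sequence $(q_j(\xi))_j$. So $q$ is the required extension.
\end{proof}

\begin{proposition}\label{prop:cc}
$\PP_\zeta$ satisfies the $\kappa$-chain condition. Hence it preserves all cardinals and cofinalities.
\end{proposition}
\begin{proof}
Let $(p_i)_{i<\kappa}$ be a family of conditions. For each $i$ of cofinality $\lambda$ take a flat extension $q_i$ of $p_i$ with domain $u_i$ as in Lemma~\ref{lemma:flat}. Let $Z_i$ be its support, and let $(u_i,b_{i,\xi})$ be its value at $\xi\in Z_i$.

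The set $u_i\cap i$ is bounded in $i$. By Fodor's lemma there is $\rho<\kappa$ such that $u_i\cap i\subseteq\rho$ for $\kappa$ many $i$. Since $\lambda^\mu=\lambda$, we can pass to a set $I$ of $\kappa$ many indices with the following properties, which are arranged one after another.
\begin{enumerate}
\item The set $u_i\cap i$ is the same set $r$ for all $i\in I$.
\item If $i<i'$ are in $I$, then $u_i\subseteq i'$. Consequently $u_i\cap u_{i'}=r$.
\item There is a set $Z$ such that $Z_i\cap Z_{i'}=Z$ for all distinct $i,i'\in I$.
\item For each $\xi\in Z$ the restriction of $b_{i,\xi}$ to $r$ does not depend on $i\in I$.
\end{enumerate}
Property (3) is given by the $\Delta$-system lemma. For (4), note that each of these restrictions is a function from a set of finite tuples in $r$ to $\lambda$. So the whole family of restrictions, for $\xi\in Z$, has at most $\lambda^\mu=\lambda$ possible values. This is where the bound on the size of the groups is used.

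Take $i<i'$ in $I$. We define a common extension $q$ of $q_i$ and $q_{i'}$ with support $Z_i\cup Z_{i'}$ by recursion. If $\xi$ lies in only one of the two supports, we copy the corresponding coordinate. If $\xi\in Z$, then the restriction of $q$ to $\xi$ forces that $(u_i,b_{i,\xi})$ and $(u_{i'},b_{i',\xi})$ are conditions in $\dot\QQ_\xi$. They agree on the intersection $r$ of their domains, which has cofinality $\omega$. By Lemma~\ref{lemma:glue}(2), applied in the extension by $\PP_\xi$, they are forced to be compatible. We let $q(\xi)$ be a name for a common extension. Thus $p_i$ and $p_{i'}$ are compatible.

Cardinals and cofinalities up to $\lambda$ are preserved by $\lambda$-closedness, and those from $\kappa=\lambda^+$ on are preserved by the chain condition.
\end{proof}

\begin{theorem}\label{th:forcing}
Let $n\geq3$ and assume that $2^{\aleph_{n-2}}=\aleph_{n-1}$. Then there is a forcing extension with the same cardinals, the same cofinalities and the same $\omega_{n-2}$-sequences of ordinals, in which the following holds for every inverse system $S$ indexed by $\omega_n$ that consists of abelian groups of cardinality less than $\aleph_n$:
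\begin{enumerate}
\item ${\lim}^{n+1}S=0$;
\item if $S$ is sequentially Mittag-Leffler, then ${\lim}^nS=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Set $\theta=2^\kappa$. Then $\theta^\kappa=\theta$ and $\cf\theta>\kappa$. In any iteration of the above kind of length at most $\theta$, the flat conditions form a dense subset of cardinality at most $\theta^\mu\cdot\kappa^\mu=\theta$. By Proposition~\ref{prop:cc}, there is a set of at most $\theta^\kappa=\theta$ names that represents all subsets of $\kappa$ in the extension. Each triple $(S,k,c)$ can be coded by a subset of $\kappa$.

We define an iteration of length $\theta$ by the usual bookkeeping, so that for every $\xi<\theta$ each of these $\PP_\xi$-names is considered at some stage $\zeta\geq\xi$. If the name considered at stage $\zeta$ codes an admissible triple $(S,k,c)$ in the extension by $\PP_\zeta$, we force with $\QQ(S,c)$. Otherwise we use the admissible triple $(0,n,0)$.

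Let $(S,k,c)$ be admissible in the extension by $\PP_\theta$. By the chain condition and the inequality $\cf\theta>\kappa$, it belongs to an intermediate extension. So it is considered at some stage $\zeta$. All the models involved have the same countable sequences of ordinals. Therefore they have the same subsequences of $S$ and the same cochains on them, and the triple is already admissible at stage $\zeta$. The forcing at this stage adds a cochain $b$ on $\kappa$ with $\partial b=c$. So in the final model every admissible cocycle is a coboundary, which gives (1) and (2).
\end{proof}

\begin{corollary}\label{cor:main}
For $n\geq3$ the following statements are equivalent:
\begin{enumerate}
\item $2^{\aleph_{n-2}}=\aleph_{n-1}$;
\item in some cardinal-preserving forcing extension $H^n(\omega_n,D(\ZZ))=0$;
\item in some cardinal-preserving forcing extension ${\lim}^nS=0$ for every sequentially Mittag-Leffler system $S$ indexed by $\omega_n$ with $|S_\alpha|<\aleph_n$ for all $\alpha$.
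\end{enumerate}
\end{corollary}
\begin{proof}
$(1)\Rightarrow(3)$ is Theorem~\ref{th:forcing}.

$(3)\Rightarrow(2)$. The system $D(\ZZ)$ is epimorphic, and $|D(\ZZ)_\alpha|<\aleph_n$ for $\alpha<\omega_n$.

$(2)\Rightarrow(1)$. If (1) fails, then $2^{\aleph_{n-2}}\geq\aleph_n$. This inequality remains true in every cardinal-preserving extension, so (2) fails by Theorem~\ref{th:arith}.
\end{proof}

\begin{corollary}
The statement $\check H^n(\omega_n;\ZZ)\neq0$ is provable in ZFC for $n=1,2$. If ZFC is consistent, then for every $n\geq3$ this statement is independent of ZFC.
\end{corollary}
\begin{proof}
Recall that $\check H^n(\omega_n;\ZZ)\cong H^n(\omega_n,D(\ZZ))$ for $n\geq1$ \cite{BL,Be1}. The case $n=1$ is classical \cite{To,BL}, and the case $n=2$ is Theorem~\ref{th:two}. For $n\geq3$ the group is nonzero in any model of $2^{\aleph_0}\geq\aleph_n$ by Theorem~\ref{th:arith}. It is zero in a forcing extension of any model of the generalized continuum hypothesis by Theorem~\ref{th:forcing}.
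\end{proof}

\end{document}
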